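\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{oss}[deff]{Remark}
\newtheorem{example}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\title{The Optimal Lower Bound for Nodal Length on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Math Subject Classification 2020} Primary: 58J50, 35B05. Secondary: 35J05, 35P15.}

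\begin{document}

\begin{abstract}
In this paper we determine the best constant in the Br\"uning--Yau lower bound for the length of nodal sets. On a closed surface $M$ with Gauss curvature $K$, the nodal set of an eigenfunction with eigenvalue $k^2$ has length at least $\frac{k}{\pi}\mathrm{Area}(M)-\frac{\pi^2-4}{8\pi k}\int_M K^-$, and both constants are optimal. The inequality follows from an exact formula for the nodal length. We also find the cases of equality, prove a local version, and show that the least nodal length of a spherical harmonic of degree $n$ is $4n+2+o(1)$.
\end{abstract}
\maketitle

\section*{Introduction}

Fix $k>0$, and let $u$ be a non-zero real solution of $u''+k^2u=0$ on $\R$. Consecutive zeros of $u$ are $\pi/k$ apart, so that
\begin{equation}\label{eq:1d}
\#\{x\in I\colon u(x)=0\}\ge \frac{k}{\pi}\abs{I}-1
\end{equation}
for every bounded open interval $I$. The zeros can also be counted without solving the equation. Indeed, the angle $\arctan(u'/(ku))$ of Pr\"ufer (cf.~\cite{Prufer}) has derivative $-k$ where $u\neq0$, and jumps by $\pi$ at each zero.

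The density $k/\pi$ is critical for two much larger classes of functions:
\begin{itemize}
\item[{\tiny $\bullet$}] the real zeros of a non-zero bounded function with spectrum in $[-k,k]$ have density at most $k/\pi$ (cf.~\cite{Levin});
\item[{\tiny $\bullet$}] the sign changes of a non-zero bounded real function with spectrum outside $(-k,k)$ have lower density at least $k/\pi$ (cf.~\cite{EremenkoNovikov}).
\end{itemize}

\medskip

In two variables, zeros are replaced by curves. Let $M$ be a closed Riemannian surface of area $\abs{M}$, let $u$ be a non-zero real solution of $\Delta u+k^2u=0$, and denote by $\ell(Z_u)$ the length of its nodal set $Z_u=u^{-1}(0)$. Four aspects of the existing theory bear on our results: the order of growth of $\ell(Z_u)$; explicit constants; inequalities for a single nodal domain; integral formulas.

As for the order of growth, Br\"uning~\cite{Bruning} and, independently, Yau proved that $\ell(Z_u)\ge c_Mk$ for some $c_M>0$. The analogous bound in higher dimensions is one half of a conjecture of Yau (cf.~\cite{Yau}). It was obtained by Donnelly and Fefferman~\cite{DonnellyFefferman} for analytic metrics, and by Logunov~\cite{Logunov} for smooth ones.

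The next question is the value of the constant. What is the largest $c$ such that
\begin{equation}\label{eq:problem}
\ell(Z_u)\ge (c-o(1))\,k\abs{M}\qquad\text{as } k\to\infty
\end{equation}
on every closed surface? The functions $\cos(kx_1)$ on a flat torus show that $c\le 1/\pi=0.318\ldots$ In the other direction, denoting by $j_1<j_2<\cdots$ the positive zeros of the Bessel function $J_0$, the known estimates are these:
\begin{itemize}
\item[{\tiny $\bullet$}] for plane membranes, Br\"uning and Gromes~\cite{BruningGromes} obtained the constant $1/(2j_1)=0.207\ldots$;
\item[{\tiny $\bullet$}] for closed surfaces, Savo~\cite{Savo} proved that $\ell(Z_u)\ge \frac1{11}k\abs{M}$ if $k$ is large or the curvature is non-negative;
\item[{\tiny $\bullet$}] for spherical harmonics of degree $n$, Gichev~\cite{Gichev} proved that $\frac{2\pi}{j_1}(n+\frac12)\le \ell(Z_u)\le 2\pi n$. The upper bound is attained. The lower bound corresponds again to the constant $1/(2j_1)$, whereas the nodal length of the zonal harmonics is asymptotic to $4n$, which corresponds to $1/\pi$.
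\end{itemize}
To our knowledge, the best constant has not been determined so far, even for the round sphere.

For a single domain, the constant $\pi$ does appear in the literature. If $\Omega$ is a simply or doubly connected plane domain with first Dirichlet eigenvalue $k^2$, then
\begin{equation}\label{eq:Polya}
k\abs{\Omega}\le \frac\pi2\,\ell(\partial\Omega),
\end{equation}
by P\'olya's method of interior parallels (cf.~\cite{Polya}, and also~\cite{PayneWeinberger,Osserman}). Summing~\eqref{eq:Polya} over the nodal domains would give $c=1/\pi$. However,~\eqref{eq:Polya} is false for domains with many small holes, and nodal domains may have any number of holes.

Finally, several identities relate the nodal set to integrals over $M$. Those of Dong~\cite{Dong} and of Sogge and Zelditch~\cite{SoggeZelditch} rest on the equality $(\Delta+k^2)\abs{u}=2\abs{\nabla u}\,\dd\ell|_{Z_u}$. Angst and Poly~\cite{AngstPoly} and Jubin~\cite{Jubin} express the measure of the zero set of a general non-degenerate function by integrating the divergence of a vector field which jumps across it. We shall use this same principle. In general the resulting integrands have no sign, and our contribution is a choice of the vector field for which the integrand equals $k^2$, plus a square, plus a curvature term.

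\section{Statement of the Main Results}\label{sec:1}

We shall prove that the best constant in~\eqref{eq:problem} is $1/\pi$, and that~\eqref{eq:1d} has an exact counterpart in the plane.

Throughout, $M$ is a connected smooth Riemannian surface without boundary, orientable or not. We call it \emph{closed} if it is compact. We denote by $K$ its Gauss curvature, and set $K^\pm\coloneqq\max(\pm K,0)$ and $\Delta\coloneqq\dive\nabla$. Length (that is, one-dimensional Hausdorff measure) is denoted by $\ell$, and area by $\abs{\,\cdot\,}$, or by $\dd A$ in integrals.

\begin{deff}
An \emph{eigenfunction with frequency $k>0$} is a real $u\in C^\infty(M)$, not identically zero, such that $\Delta u+k^2u=0$. We set
\[
Z_u\coloneqq\{u=0\},\qquad S_u\coloneqq\{u=0,\ \nabla u=0\},\qquad R_u\coloneqq\{u\neq0,\ \nabla u\neq0\},
\]
and we denote by $m(x)$ the order of vanishing of $u$ at $x\in Z_u$.
\end{deff}

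The set $S_u$ is discrete, and the complement of $R_u$ has zero area (cf.~Lemma~\ref{lem:local}).

\begin{deff}
The \emph{Pr\"ufer angle} $\theta\colon M\setminus S_u\to[0,\pi/2]$ of $u$, and its \emph{normal field} $\nu$ on $R_u$, are
\[
\theta\coloneqq\arctan\frac{\abs{\nabla u}}{k\abs{u}}\qquad\text{and}\qquad\nu\coloneqq\frac{\nabla\abs{u}}{\abs{\nabla u}},
\]
with $\theta=\pi/2$ on $Z_u\setminus S_u$. For $t\in[0,\pi/2]$, we also set
\[
b(t)\coloneqq\frac{t^2-\sin^2t}{2},\qquad w(t)\coloneqq b'(t)\sin t\cos t,\qquad b_0\coloneqq b\Big(\frac\pi2\Big)=\frac{\pi^2-4}{8}.
\]
\end{deff}

Since $b'(t)=t-\sin t\cos t$, we have $0<b<b_0$ and $w>0$ on $(0,\pi/2)$. Our first result is the following identity, where $\abs{\nabla\nu}$ is the Hilbert--Schmidt norm of the covariant derivative of $\nu$.

\begin{teo}[Length Formula]\label{teo:formula}
Let $u$ be an eigenfunction with frequency $k$ on a closed surface $M$. Then,
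\begin{equation}\label{eq:formula}
\begin{split}
\pi k\,\ell(Z_u)=k^2\abs{M}&+\int_{R_u}w(\theta)\abs{\nabla\nu}^2\,\dd A\\
&+\int_Mb(\theta)K\,\dd A+2\pi b_0\sum_{x\in S_u}(m(x)-1),
\end{split}
\end{equation}
and all the terms are finite.
\end{teo}

The only term in~\eqref{eq:formula} which can be negative is the one containing $K$, and it is bounded independently of $u$. This leads to the answer to the question raised in the Introduction.

\begin{teo}[Sharp Br\"uning--Yau Inequality]\label{teo:main}
Let $u$ be an eigenfunction with frequency $k$ on a closed surface $M$. Then,
\begin{equation}\label{eq:main}
\ell(Z_u)\ge\frac k\pi\abs{M}-\frac{\pi^2-4}{8\pi k}\int_MK^-\,\dd A.
\end{equation}
Equality holds if and only if $M$ is flat and the lift of $u$ to $\R^2$ has the form $x\mapsto a\cos(\langle\xi,x\rangle+\phi)$, with $a,\phi\in\R$ and $\abs{\xi}=k$.
\end{teo}

Thus, $\ell(Z_u)\ge k\abs{M}/\pi$ for \emph{every} eigenfunction when $K\ge0$. The cases of equality show that $\frac1\pi$ cannot be increased, not even asymptotically. We shall see in Proposition~\ref{prop:second} that $\frac{\pi^2-4}{8\pi}$ cannot be decreased.

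On the sphere,~\eqref{eq:main} is accurate up to an error which tends to $0$.

\begin{cor}\label{cor:sphere}
Let $L_n$ be the infimum of the nodal lengths of the non-zero real spherical harmonics of degree $n\ge 2$ on the unit sphere of $\R^3$. There is an absolute constant $C$ such that
\[
4\sqrt{n(n+1)}\le L_n\le 4\sqrt{n(n+1)}+C\,\frac{\log n}{n}.
\]
The upper bound is satisfied by the nodal length of the zonal harmonics.
\end{cor}

The constant $1/\pi$ persists locally, with no assumption on the growth or the boundary values of $u$. By a \emph{disc} in $M$ we mean the interior of the image of a smooth embedding of the closed unit disc.

\begin{teo}[Local Inequality]\label{teo:local}
Let $U$ be a disc in $M$, and let $u$ be an eigenfunction with frequency $k$ on $U$. Then,
\begin{equation}\label{eq:local}
\ell(Z_u)\ge\frac k\pi\abs{U}-\frac12\ell(\partial U)-\frac{\pi^2-4}{8\pi k}\int_UK^+\,\dd A.
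\end{equation}
\end{teo}

\begin{example}\label{ex:plane}
If $u$ is any real solution of $\Delta u+k^2u=0$ on a Euclidean disc of radius $R$, then
\[
\ell(Z_u)\ge kR^2-\pi R.
\]
Both terms are optimal, since $u(x)=J_0(k\abs{x})$ attains this bound up to $O(\log R)$ along a sequence of radii (cf.~Proposition~\ref{prop:Bessel}).
\end{example}

A conformal change of the metric extends Theorem~\ref{teo:local} to Schr\"odinger operators.

\begin{cor}\label{cor:semi}
Take a real $W\in C^\infty(M)$ and two real sequences $h_j\to0^+$ and $E_j\to E$. For every $j$, let $u_j$ be a non-zero real solution of $-h_j^2\Delta u_j+Wu_j=E_ju_j$ on $M$. Then, for every open subset $O$ of $M$,
\[
\liminf_{j\to\infty}h_j\,\ell(Z_{u_j}\cap O)\ge\frac1\pi\int_O\sqrt{(E-W)^+}\,\dd A.
\]
\end{cor}

For $W=0$ and $E_j=1$, this implies that every weak limit of the normalized nodal measures $k^{-1}\dd\ell|_{Z_u}$, as $k\to\infty$, dominates $\pi^{-1}\dd A$.

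\begin{oss}
We do not prove that the zonal harmonics minimize the nodal length exactly in each degree. Nor do we obtain anything in dimension three or more, because Lemma~\ref{lem:unit} below is specific to surfaces.
\end{oss}

The remaining sections are arranged in this way. In Section~\ref{sec:2} we construct the vector field on which all the proofs are based, and compute its divergence (cf.~Proposition~\ref{prop:div}). Section~\ref{sec:3} contains the proofs of Theorems~\ref{teo:formula} and~\ref{teo:main}. In Section~\ref{sec:4} we extend~\eqref{eq:Polya} to arbitrary topology and curvature (cf.~Proposition~\ref{prop:Polya}), and deduce Theorem~\ref{teo:local} and Corollary~\ref{cor:semi}. Section~\ref{sec:5} is devoted to the optimality of the constants and to Corollary~\ref{cor:sphere}.

\section{Analysis of the Pr\"ufer Angle}\label{sec:2}

Here $u$ is an eigenfunction with frequency $k$ on $M$, which need not be closed.

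\subsection{Singular Points}

The next lemma is standard (cf.~\cite{Cheng}). We include the proof in order to have the precise estimates at hand. It relies on Aronszajn's theorem~\cite{Aronszajn}, according to which $u$ cannot vanish to infinite order at any point.

\begin{lem}\label{lem:local}
Take $x\in Z_u$, set $m\coloneqq m(x)$, and let $(r,\phi)$ be geodesic polar coordinates centred at $x$.
\begin{enumerate}
\item[\textnormal{(1)}] Near $x$, the set $Z_u$ consists of $2m$ arcs issuing from $x$, which are smooth up to $x$ and form equal angles there.
\item[\textnormal{(2)}] For small $r>0$, one has $\nabla u\neq0$ and
\[
\frac{\abs{u}}{\abs{\nabla u}}=O(r),\qquad\abs[\big]{\nabla\log\abs{\nabla u}}=O\Big(\frac1r\Big),\qquad\partial_r\log\abs{\nabla u}=\frac{m-1}{r}+O(1).
\]
\end{enumerate}
Moreover, $S_u$ is discrete and $\abs{M\setminus R_u}=0$.
\end{lem}

\begin{proof}
In normal coordinates at $x$, the equation forces the first non-zero homogeneous term of the Taylor expansion of $u$ to be harmonic. After a rotation, this term is $ar^m\cos(m\phi)$, with $a\neq0$. The function $r^{-m}u$ is smooth in $(r,\phi)$ up to $r=0$, where it has $2m$ simple zeros, so that (1) follows from the implicit function theorem. Further, $\abs{\nabla u}^2-a^2m^2r^{2m-2}$ is a smooth function near $x$ which vanishes at $x$ to order at least $2m-1$. This gives (2), and shows that $S_u$ is discrete.

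By (1), $\abs{Z_u}=0$. Finally, the Hessian of $u$ vanishes almost everywhere on $\{\nabla u=0\}$, so that $u=-k^{-2}\Delta u=0$ almost everywhere on this set. Hence, $\abs{M\setminus R_u}=0$.
\end{proof}

\subsection{A Divergence Identity}

We recall the classical expression of the Gauss curvature as a divergence, which goes back to Bonnet and Liouville.

\begin{lem}\label{lem:unit}
Let $\nu$ be a smooth unit vector field on an open subset of $M$, and set
\[
Y\coloneqq(\dive\nu)\nu-\nabla_\nu\nu.
\]
Then, $Y$ does not change if $\nu$ is replaced by $-\nu$, and
\[
\langle Y,\nu\rangle=\dive\nu,\qquad\abs{Y}=\abs{\nabla\nu},\qquad\dive Y=-K.
\]
\end{lem}

\begin{proof}
Complete $\nu$ to a local orthonormal frame $(\nu,\tau)$. There are two functions $\kappa,\gamma$ such that
\[
\nabla_\tau\nu=\kappa\tau,\qquad\nabla_\nu\nu=\gamma\tau,\qquad\nabla_\tau\tau=-\kappa\nu,\qquad\nabla_\nu\tau=-\gamma\nu.
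\]
Thus, $\dive\nu=\kappa$, $\dive\tau=-\gamma$, and $Y=\kappa\nu-\gamma\tau$, whence all the assertions but the last one. Since $[\tau,\nu]=\kappa\tau+\gamma\nu$,
\[
K=\langle\nabla_\tau\nabla_\nu\nu-\nabla_\nu\nabla_\tau\nu-\nabla_{[\tau,\nu]}\nu,\tau\rangle=\partial_\tau\gamma-\partial_\nu\kappa-\kappa^2-\gamma^2=-\dive Y.\qedhere
\]
\end{proof}

From now on, $\nu$ is the normal field of $u$, and $Y$ is the associated field on $R_u$. Since $Y$ may be computed from $\nabla u/\abs{\nabla u}$ as well, it extends smoothly across $Z_u\setminus S_u$.

\begin{deff}
On $R_u$, we define
\[
X\coloneqq-k\theta\,\nu-b(\theta)\,Y.
\]
\end{deff}

The first summand reproduces the one-dimensional counting argument. Its divergence contains a term which is linear in the curvature $\dive\nu$ of the level lines, and the function $b$ is chosen so that the second summand cancels that term.

\begin{prop}\label{prop:div}
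The field $X$ has the following properties:
\begin{enumerate}
\item[\textnormal{(1)}] on $R_u$,
\begin{equation}\label{eq:div}
\dive X=k^2+w(\theta)\abs{\nabla\nu}^2+b(\theta)K;
\end{equation}
\item[\textnormal{(2)}] $X$ extends smoothly to each of the two surfaces with boundary $M_\pm\coloneqq\{\pm u\ge0\}\setminus S_u$;
\item[\textnormal{(3)}] if $\mathbf n$ is the outer unit normal of $M_\pm$, then the corresponding extension satisfies
\[
\langle X,\mathbf n\rangle=\frac{\pi k}{2}-b_0\langle Y,\mathbf n\rangle\qquad\text{on }\partial M_\pm=Z_u\setminus S_u.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $u$ with $-u$ does not affect $\theta$, $\nu$, $Y$, so that we may work where $u\ge 0$.

(1) Set $p\coloneqq\abs{\nabla u}$, so that $\nabla u=p\nu$. By the symmetry of the Hessian,
\[
\nabla p=\nabla_\nu\nabla u=(\partial_\nu p)\nu+p\nabla_\nu\nu,
\]
while the equation reads $\partial_\nu p+p\dive\nu=-k^2u$. Therefore,
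\begin{equation}\label{eq:gradp}
\nabla p=-k^2\abs{u}\,\nu-pY.
\end{equation}
Consequently,
\[
\nabla\theta=\frac{ku\nabla p-kp\nabla u}{k^2u^2+p^2}=-k\nu-\sin\theta\cos\theta\;Y.
\]
Using Lemma~\ref{lem:unit}, we obtain
\begin{align*}
\dive(\theta\nu)&=-k+(\theta-\sin\theta\cos\theta)\dive\nu=-k+b'(\theta)\dive\nu,\\
\dive(b(\theta)Y)&=-k\,b'(\theta)\dive\nu-w(\theta)\abs{\nabla\nu}^2-b(\theta)K.
\end{align*}
Multiplying the first equality by $-k$ and subtracting the second one, we get~\eqref{eq:div}.

(2) Where $u>0$, the field $V\coloneqq\nabla u/(ku)$ is smooth and $\theta=\arctan\abs{V}$. By~\eqref{eq:gradp},
\[
\theta\nu=\frac{\arctan\abs{V}}{\abs{V}}\,V\qquad\text{and}\qquad b(\theta)Y=-\frac{b(\arctan\abs{V})}{\abs{V}^2}\,\frac{\nabla(p^2+k^2u^2)}{2k^2u^2}.
\]
The functions $t^{-1}\arctan t$ and $t^{-2}b(\arctan t)$ extend to even real-analytic functions on $\R$, so that they are smooth functions of $t^2$. Thus, $X$ extends smoothly across the critical points of $u$ in $\{u>0\}$. Near a point of $Z_u\setminus S_u$, both $\nabla u/p$ and $\frac\pi2-\arctan(ku/p)$ are smooth, and they coincide with $\nu$ and $\theta$ where $u>0$. Hence, $X$ is smooth up to the boundary.

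(3) On the boundary, $\theta=\pi/2$ and $\mathbf n=-\nu$.
\end{proof}

\section{The Length Formula and its Consequences}\label{sec:3}

We now integrate~\eqref{eq:div}. The terms $\langle Y,\mathbf n\rangle$ coming from the two sides of a nodal line cancel, so that the topology of the nodal domains plays no role.

\begin{proof}[Proof of Theorem~\ref{teo:formula}]
\textsc{Step I.} Take $\varphi\in C^\infty_c(M\setminus S_u)$, and apply the divergence theorem to $\varphi X$ on $M_+$ and on $M_-$. The two outer normals along $Z_u\setminus S_u$ are opposite, while $Y$ is the same on both sides. By Proposition~\ref{prop:div} and the equality $\abs{M\setminus R_u}=0$, the sum of the two identities is
\begin{equation}\label{eq:weak}
\pi k\int_{Z_u}\varphi\,\dd\ell=\int_{R_u}\varphi\,\big(k^2+w(\theta)\abs{\nabla\nu}^2+b(\theta)K\big)\,\dd A+\int_{R_u}\langle X,\nabla\varphi\rangle\,\dd A.
\end{equation}
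If $S_u$ is empty, it suffices to choose $\varphi=1$.

\textsc{Step II.} In general, $S_u$ is finite. Take $x\in S_u$, and let $r$ be the distance from $x$. By~\eqref{eq:gradp} and Lemma~\ref{lem:local},
\[
\theta=\frac\pi2+O(r)\qquad\text{and}\qquad Y=-\nabla\log\abs{\nabla u}+O(r)
\]
on $R_u$, as $r\to0$. Since $w(\pi/2)=0$, the same lemma gives
\begin{equation}\label{eq:near}
w(\theta)\abs{\nabla\nu}^2=O\Big(\frac1r\Big)\qquad\text{and}\qquad\langle X,\nabla r\rangle=\frac{b_0(m(x)-1)}{r}+O(1).
\end{equation}
Outside any neighbourhood of $S_u$, the function $w(\theta)\abs{\nabla\nu}^2$ is bounded, by (1) and (2) of Proposition~\ref{prop:div}. Hence, it is integrable on $R_u$.

Fix a smooth non-decreasing function $\eta$ on $[0,\infty)$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For small $\eps>0$, let $\varphi_\eps$ be equal to $\eta(r/\eps)$ near each point of $S_u$, and to $1$ elsewhere. The geodesic circle of radius $r$ has length $2\pi r+O(r^2)$, so that~\eqref{eq:near} yields
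\[
\int_{R_u}\langle X,\nabla\varphi_\eps\rangle\,\dd A=\sum_{x\in S_u}\int_\eps^{2\eps}\frac{\eta'(r/\eps)}{\eps}\big(2\pi b_0(m(x)-1)+O(r)\big)\,\dd r.
\]
This tends to $2\pi b_0\sum_{x\in S_u}(m(x)-1)$ as $\eps\to0$. Since $\varphi_\eps$ increases to $1$ on $M\setminus S_u$, we may pass to the limit in~\eqref{eq:weak} and obtain~\eqref{eq:formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
By Theorem~\ref{teo:formula}, the difference between the two sides of~\eqref{eq:main}, multiplied by $\pi k$, equals
\[
\int_{R_u}\big(w(\theta)\abs{\nabla\nu}^2+b(\theta)K^++(b_0-b(\theta))K^-\big)\,\dd A+2\pi b_0\sum_{x\in S_u}(m(x)-1).
\]
Every summand is non-negative, whence~\eqref{eq:main}.

Assume that equality holds. On the dense open set $R_u$ we have $0<\theta<\pi/2$, so that $K=0$ and $\nabla\nu=0$ there. Then, $M$ is flat and its universal cover is $\R^2$. On some open subset of $\R^2$, the gradient of the lift of $u$ has constant direction. Being real-analytic, the lift depends on a single linear coordinate on the whole of $\R^2$, and therefore has the asserted form. Conversely, for such a function $K=0$, $\nabla\nu=0$, and $S_u=\emptyset$, so that equality holds.
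\end{proof}

\section{P\'olya's Inequality and Local Estimates}\label{sec:4}

We denote by $\lambda_1(\Omega)$ the first Dirichlet eigenvalue of a domain $\Omega$, and by $\chi(\Omega)$ its Euler characteristic. On a single domain, the term $\langle Y,\mathbf n\rangle$ no longer cancels, and we evaluate it by means of the Gauss--Bonnet theorem.

\begin{prop}\label{prop:Polya}
Let $\Omega$ be the interior of a compact connected surface with non-empty smooth boundary, and set $k\coloneqq\sqrt{\lambda_1(\Omega)}$. Then,
\begin{equation}\label{eq:Polya2}
\abs{\Omega}\le\frac{\pi}{2k}\,\ell(\partial\Omega)+\frac{b_0}{k^2}\Big(\int_\Omega K^+\,\dd A-2\pi\chi(\Omega)\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $u>0$ be the first Dirichlet eigenfunction. It is smooth up to the boundary, where $\nabla u\neq0$ by Hopf's lemma. The proof of Proposition~\ref{prop:div} then shows that $X$ is smooth on $\overline\Omega$, and that
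\[
\langle X,\mathbf n\rangle=\frac{\pi k}2+b_0\dive\nu=\frac{\pi k}2-b_0\kappa_g
\]
on $\partial\Omega$, where $\kappa_g$ is the geodesic curvature. Since $\int_{\partial\Omega}\kappa_g\,\dd\ell=2\pi\chi(\Omega)-\int_\Omega K\,\dd A$, integration of~\eqref{eq:div} gives
\[
k^2\abs{\Omega}+\int_{R_u}w(\theta)\abs{\nabla\nu}^2\,\dd A=\frac{\pi k}2\ell(\partial\Omega)-2\pi b_0\chi(\Omega)+\int_\Omega(b_0-b(\theta))K\,\dd A.
\]
To conclude, recall that $w\ge0$ and $0\le b_0-b\le b_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:local}]
\textsc{Step I.} Identify $\overline U$ with the closed unit disc of $\R^2$ by a diffeomorphism, and let $U_s$ be the concentric disc of radius $s<1$. The set $S_u$ is countable, and $Z_u\setminus S_u$ is a smooth curve. By Sard's theorem, for almost every $s$ the circle $\partial U_s$ avoids $S_u$ and is transversal to $Z_u$. It is enough to prove~\eqref{eq:local} for the restriction of $u$ to these discs, and then to let $s\to1$. We may thus assume that $u$ is defined near $\overline U$, and that $\partial U$ avoids $S_u$ and is transversal to $Z_u$.

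By Lemma~\ref{lem:local}, $\Gamma\coloneqq(Z_u\cap U)\cup\partial U$ is then a finite plane graph, once a vertex has been added on each of its smooth closed components. Let $\Omega_1,\dots,\Omega_N$ be its bounded faces, that is, the components of $U\setminus Z_u$. Since $u$ changes sign across every edge contained in $Z_u$, each such edge separates two distinct faces. Hence,
\begin{equation}\label{eq:lengths}
\sum_{i=1}^N\ell(\partial\Omega_i)=2\ell(Z_u\cap U)+\ell(\partial U).
\end{equation}

\textsc{Step II.} Inequality~\eqref{eq:Polya2} holds for each $\Omega_i$, with $k$ replaced by $k_i\coloneqq\sqrt{\lambda_1(\Omega_i)}$. Indeed, near a vertex, $\Omega_i$ is a finite union of curvilinear sectors. Rounding off these corners in smaller and smaller neighbourhoods of the vertices, we obtain smoothly bounded subdomains of $\Omega_i$ which are homeomorphic to $\Omega_i$, and whose areas and perimeters converge to those of $\Omega_i$. Their first eigenvalues converge to $k_i^2$, because each compact subset of $\Omega_i$ is eventually contained in them.

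Since $\abs{u}$ is a positive solution of $\Delta v+k^2v=0$ on $\Omega_i$, we have $k_i\ge k$. In addition, $\chi(\Omega_i)\le1$. Therefore,
\begin{equation}\label{eq:outer}
\abs{\Omega_i}\le\frac{\pi}{2k}\ell(\partial\Omega_i)+\frac{b_0}{k^2}\Big(\int_{\Omega_i}K^+\,\dd A+2\pi(1-\chi(\Omega_i))\Big).
\end{equation}
Call $\Omega_i$ an \emph{inner} face if $\partial\Omega_i\subseteq Z_u$. In this case $\abs{u}$ is a positive Dirichlet eigenfunction of $\Omega_i$, so that $k_i=k$, and we may subtract $2\pi b_0/k^2$ from the right-hand side of~\eqref{eq:outer}. If $N_0$ is the number of inner faces, summation and~\eqref{eq:lengths} give
\[
\abs{U}\le\frac\pi k\Big(\ell(Z_u\cap U)+\frac12\ell(\partial U)\Big)+\frac{b_0}{k^2}\int_UK^+\,\dd A+\frac{2\pi b_0}{k^2}\Big(\sum_{i=1}^N(1-\chi(\Omega_i))-N_0\Big).
\]

\textsc{Step III.} It remains to show that the last term is not positive. Let $\Gamma_0$ be the component of $\Gamma$ containing $\partial U$, set $\Gamma'\coloneqq\Gamma\setminus\Gamma_0$, and let $q$ be the number of components of $\Gamma'$. Euler's formula for plane graphs gives $N=q+1-\chi(\Gamma)$. By additivity, $\chi(\Gamma)+\sum_i\chi(\Omega_i)=\chi(\overline U)=1$. Consequently,
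\[
\sum_{i=1}^N(1-\chi(\Omega_i))=q.
\]
Every vertex of $\Gamma'$ has degree at least $2$, so that $\chi(\Gamma')\le0$ and $\Gamma'$ has $q-\chi(\Gamma')\ge q$ bounded faces. The graph $\Gamma_0$ is connected, contains $\partial U$, and is disjoint from $\Gamma'$, so that it lies in the unbounded face of $\Gamma'$. Hence, each bounded face of $\Gamma'$ is an inner face of $\Gamma$, and $N_0\ge q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
Fix $\delta\in(0,1)$. Let $U$ be a disc whose closure is contained in $O\cap\{W<E\}$, and such that
\[
\min_{\overline U}\sqrt{E-W}\ge\delta\max_{\overline U}\sqrt{E-W}.
\]
Denote by $g$ the metric of $M$. For large $j$, the tensors $g_j\coloneqq(E_j-W)g$ are metrics near $\overline U$, and they converge smoothly to $(E-W)g$. The Laplacian of $g_j$ is $(E_j-W)^{-1}\Delta$, so that $u_j$ is an eigenfunction with frequency $1/h_j$ on $(U,g_j)$; it does not vanish identically there, by unique continuation. Theorem~\ref{teo:local} then gives
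\[
h_j\,\ell(Z_{u_j}\cap U)\max_{\overline U}\sqrt{E_j-W}\ge\frac1\pi\int_U(E_j-W)\,\dd A-O(h_j),
\]
whence
\[
\liminf_{j\to\infty}h_j\,\ell(Z_{u_j}\cap U)\ge\frac\delta\pi\int_U\sqrt{E-W}\,\dd A.
\]
By Vitali's covering theorem, countably many disjoint discs of this kind cover almost all of $O\cap\{W<E\}$. We sum over these discs using Fatou's lemma, and then let $\delta\to1$.
\end{proof}

\section{Optimality of the Constants}\label{sec:5}

We begin with the curvature term. The proof of Theorem~\ref{teo:main} indicates where the curvature should be placed: negative near the nodal set, and positive near the extrema of $u$.

\begin{prop}\label{prop:second}
Inequality~\eqref{eq:main} fails if $\frac{\pi^2-4}{8\pi}$ is replaced by a smaller constant.
\end{prop}

\begin{proof}
Take $\delta\in(0,\pi/4)$ and a smooth, even, $\pi$-periodic function $\psi\ge0$, supported in $\pi\Z+[-\delta,\delta]$, with $\int_0^{2\pi}\psi=1$. There is an even $\pi$-periodic function $h$ such that $h''=\psi-\psi(\,\cdot\,-\pi/2)$. For small $\eps>0$, set $f\coloneqq1+\eps h$, and endow $M\coloneqq(\R/2\pi\Z)\times(\R/\Z)$ with the metric $\dd r^2+f(r)^2\dd s^2$. Then,
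\[
K\,\dd A=-\eps h''(r)\,\dd r\,\dd s\qquad\text{and}\qquad\int_MK^-\,\dd A=\eps.
\]
Let $k^2$ be the first Dirichlet eigenvalue of $v\mapsto-f^{-1}(fv')'$ on $(0,\pi)$, and let $u$ be the solution of $(fu')'+k^2fu=0$ on $\R$ with $u(0)=0$ and $u'(0)=1$. Since $u(\pi)=0$ and $f$ is even about $0$ and $\pi$, the function $u$ is odd about both points. It is therefore $2\pi$-periodic, and defines an eigenfunction on $M$ with $S_u=\emptyset$.

As $\eps\to0$, we have $k\to1$ and $u\to\sin$ in $C^1([0,2\pi])$, so that $\theta$ converges uniformly to $\dist(r,\frac\pi2+\pi\Z)$. Further, $\nu=\pm\partial_r$ and $\abs{\nabla\nu}=\abs{f'/f}=O(\eps)$. By Theorem~\ref{teo:formula},
\[
\begin{split}
k^2\abs{M}-\pi k\,\ell(Z_u)&=\eps\int_0^{2\pi}b(\theta)h''\,\dd r+O(\eps^2)\\
&\ge\Big(b\Big(\frac\pi2-\delta\Big)-b(\delta)-o(1)\Big)\int_MK^-\,\dd A.
\end{split}
\]
The assertion is proved, since $b(\frac\pi2-\delta)-b(\delta)\to b_0$ as $\delta\to0$.
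\end{proof}

For the last two proofs we need McMahon's formula (cf.~\cite[\S\ 15.53]{Watson})
\begin{equation}\label{eq:McMahon}
j_i=\Big(i-\frac14\Big)\pi+O\Big(\frac1i\Big).
\end{equation}

\begin{prop}\label{prop:Bessel}
Let $u(x)=J_0(\abs{x})$ on the open disc of $\R^2$ with centre $0$ and radius $R=j_n$. Then, $\ell(Z_u)=R^2-\pi R+O(\log R)$ as $n\to\infty$. In particular, the coefficient $\frac12$ in~\eqref{eq:local} cannot be decreased.
\end{prop}

\begin{proof}
By~\eqref{eq:McMahon},
\[
\ell(Z_u)=2\pi\sum_{i<n}j_i=\pi^2\Big(n^2-\frac32n\Big)+O(\log n),
\]
whereas $R^2-\pi R=\pi^2(n^2-\frac32n)+O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The lower bound is~\eqref{eq:main}, with $K=1$, $\abs{M}=4\pi$, and $k^2=n(n+1)$.

For the upper bound, let $P_n$ be the Legendre polynomial of degree $n$, and let $r_1<\dots<r_n$ be the zeros of $P_n(\cos r)$ in $(0,\pi)$. The nodal length of the zonal harmonic is $2\pi\sum_i\sin r_i$. Set
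\[
\alpha\coloneqq\frac{\pi}{n+1/2}\qquad\text{and}\qquad\phi_i\coloneqq\Big(i-\frac14\Big)\alpha,
\]
so that $r_{n+1-i}=\pi-r_i$ and $\phi_{n+1-i}=\pi-\phi_i$. By Sturm's comparison theorem, $r_i<j_i/(n+1/2)$ (cf.~\cite[\S\ 6.3]{Szego}). For $i\le(n+1)/2$, both $r_i$ and $\phi_i$ lie in $(0,\pi/2]$, so that~\eqref{eq:McMahon} gives
\[
\sin r_i\le\sin\phi_i+\frac{C'}{in}
\]
for some absolute constant $C'$. In addition,
\[
\sum_{i=1}^n\sin\phi_i=\frac{\cos(\alpha/4)}{\sin(\alpha/2)}=\frac{2n+1}{\pi}+O\Big(\frac1n\Big).
\]
By symmetry, we infer that $2\pi\sum_i\sin r_i\le4n+2+O(n^{-1}\log n)$. Since $4\sqrt{n(n+1)}=4n+2+O(1/n)$, the proof is complete.
\end{proof}

\end{document}
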